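# Minimum Cycle Bases and Gomory–Hu Trees of Planar Graphs in O(n log n) Time

Claude

*Autonomous unpublished manuscript*

**Abstract.** We compute an implicit minimum cycle basis and a Gomory–Hu tree of a weighted planar graph in O(n log n) time, with high probability. The best previous bound was O(n log³ n), also randomized. The main new tool glues boundary distance tables in time linear in their size. It also gives a deterministic O(n log n) algorithm for planar shortest paths with negative real lengths.

## 1. Introduction

A *minimum cycle basis* is a basis of least total weight for the cycle space over GF(2). A *Gomory–Hu tree* [8] is a tree on the vertex set in which each edge carries the weight of the cut it defines, and a lightest edge on the u–v path defines a minimum u–v cut. In planar graphs the two problems are dual [9].

**Previous results.** The bounds for planar graphs with nonnegative weights are as follows.

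| Authors | Time |
|---|---|
| Hartvigsen and Mardon [9] | O(n² log n) |
| Amaldi et al. [3] | O(n²) |
| Wulff-Nilsen [21] | O(n^{3/2} log n) |
| Borradaile, Sankowski and Wulff-Nilsen [5] | O(n log⁴ n) |
| Borradaile, Eppstein, Nayyeri and Wulff-Nilsen [4] | O(n log³ n) |
| **This paper** | **O(n log n)** |

An explicit basis can have size Ω(n²) [21], so the subquadratic bounds refer to implicit output. The bounds of [4, 5] use random perturbation of the weights. To our knowledge, [4] has not been improved. For general graphs with polynomially bounded integer weights, a Gomory–Hu tree takes m^{1+o(1)} time [2].

**Theorem 1.** Fix c > 0. Given an n-vertex undirected planar graph with nonnegative real weights, a randomized O(n log n)-time algorithm computes the following with probability at least 1 − n^{−c}:

1. a Gomory–Hu tree;
2. an O(n)-space representation of a minimum cycle basis, which gives the weights and nesting of the cycles and lists any one of them in time proportional to its number of edges.

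Hence an explicit basis with L edges in total takes O(n log n + L) time. The weight vector and a constant-time minimum cut oracle each take O(n log n) time.

Theorem 1 is Monte Carlo, and we do not improve the deterministic bound for all pairs. The following by-products are deterministic.

**Theorem 2.** In O(n log n) time one can compute:

1. the minimum cut values between one vertex and all others in an undirected planar graph with nonnegative weights;
2. single-source distances in a planar digraph with real lengths and no negative cycle.

Part 1 was known in O(n log³ n) time, even for digraphs [16]. Part 2 improves the O(n log² n / log log n) bound of Mozes and Wulff-Nilsen [18], who asked whether O(n log n) is possible. For integer lengths at least −C, Karczmarz [13] obtained O(n log(nC)).

**Method and credit.**

- Section 3 glues distance tables with s boundary points in O(s²) time. The tables and their Monge property come from Fakcharoenphol and Rao [7]. The monotone sweep is in the spirit of Knuth [15].
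- Section 4 decomposes a planar graph into disks whose squared perimeters sum to O(n log n). It refines the separator construction of Lipton and Tarjan [17].
- Section 5 finds all minimum cuts from one source, using exterior tables as in [5] and double covers as in [6].
- Section 6 finds all minimum cuts within a small vertex set. It adapts Reif's algorithm [20] and its variants [10, 12].
- Section 7 combines the two. Random pivots were used for Gomory–Hu trees in [1]. We use polynomially many at once, so the costs form a geometric series.

Weights are only added, subtracted and compared. We write Õ to hide polylogarithmic factors.

## 2. Preliminaries

Write λ(u,v) for the minimum u–v cut value. A graph is *generic* if it is connected, its weights are positive, and no two distinct minimum cuts have equal weight, even if they belong to different vertex pairs.

To make the input generic, connect it with zero-weight edges. Replace each w(e) by the lexicographically ordered pair w′(e) = (w(e), ρ(e)), with independent uniform ρ(e) ∈ {1,…,⌈n^{c+6}⌉}. A Gomory–Hu tree for w′ is also one for w.

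The analysis is the isolation argument of [19]. Suppose two distinct minimum cuts, for pairs π and π′, have equal weight, and let e lie in the first only. Then the lightest π-cut containing e ties with the lightest π′-cut avoiding e. For fixed π, π′, e and fixed other weights, at most one value of ρ(e) causes this tie. There are at most n⁵ triples, so the failure probability is at most n^{−c−1}.

A generic graph has a unique Gomory–Hu tree 𝒯, whose edge weights are distinct. Let e(u,v) be the lightest edge on the u–v path of 𝒯. Both sides of every minimum cut are connected.

For a subtree T of 𝒯, let G_T be obtained by contracting each component of 𝒯 − T and merging parallel edges. It is planar and generic, and its Gomory–Hu tree is the contracted 𝒯. To see this, represent each contracted component by its vertex adjacent to T in 𝒯. The minimum cut between any two representatives, or vertices of T, survives the contraction.

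The *partial tree* of a set F ⊆ E(𝒯) consists of the vertex sets of the components of 𝒯 − F, called *parts*, together with the weighted tree that F forms on them.

**Lemma 3.** Given a partial tree of a generic N-vertex planar graph, the graphs G_T for all parts T can be built in O(N log N) time. They have at most 3N vertices in total.

*Proof.* Each edge of F contributes two contracted vertices, which gives the size bound.

Root the partial tree. Place each graph edge in the graph of the lowest common ancestor of its endpoints' parts, locating its two ends there by ancestor queries. This produces all edges of each G_T except those at the vertex representing T's parent.

The weighted degree of every other vertex of G_T is known: it is a degree in G or the weight of an edge of F. So its weight to the parent vertex follows by subtraction. Discard zero weights and embed each graph in linear time. ∎

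**Duality.** Let H be the dual of G, possibly after zero-weight edges have been added to G. Vertices of G are faces of H, and weights become lengths. When we subdivide an edge of H, one piece receives its whole length.

The edges traversed an odd number of times by a closed walk W form a cut, *the cut of W*, of weight at most the length |W|. It separates u from v exactly when W crosses a fixed curve from u to v an odd number of times. In a generic graph, every minimum cut is a simple cycle of H.

**Lemma 4.** Let G be generic and let C be the cycle of its minimum u–v cut. Let Q be a walk with both ends on C that shares no edge with C. Name the two arcs of C between these ends A and A′, so that Q + A′ separates u from v and Q + A does not. (One arc is trivial if the ends coincide.) Then |A| ≤ |Q|, strictly unless A is trivial.

*Proof.* We have |Q| + |A′| ≥ |C| = |A| + |A′|. If A is nontrivial, the cut of Q + A′ misses A and so differs from C. Uniqueness then makes the inequality strict. ∎

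**Cited tools.** Section 6 uses two standard results for nonnegative lengths.

*MSSP* [14]. Given a connected plane graph of size N and a face, O(N log N) preprocessing supports O(log N)-time distance queries from any vertex of that face to any vertex. The algorithm passes through the shortest path trees of the face's vertices by O(N) edge exchanges. Keeping the current tree in a link-cut tree, we can therefore also mark the union of shortest paths for q given queries in O((N+q) log N) time.

*FR-Dijkstra* ([7], with the Monge range-minimum structure of [11]). Suppose a graph is a union of explicit edges and cliques. Each clique consists of vertices on one face of a connected plane graph, given in cyclic order. Its lengths are the distances in that graph, accessible in O(log N) time. If the explicit edges and clique vertices number s in total, a shortest path tree takes Õ(s) time, including set-up.

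## 3. Gluing distance tables

A *disk graph* is a digraph drawn without crossings in a disk, with *terminals* on the boundary. Its *table* holds the distances D(x,y) ∈ ℝ ∪ {∞} between terminals. Suppose there is no negative cycle and the pairs {x,y} and {x′,y′} interleave on the boundary, with coincidences allowed. Then the corresponding paths meet, and exchanging their tails gives

D(x,y) + D(x′,y′) ≥ D(x,y′) + D(x′,y).  (1)

Partition the cyclic sequence of terminals into one or two intervals. A *zip* takes the last terminal of an interval and the first terminal of the cyclically next interval, which is the same interval if there is only one. It identifies these two terminals and retires them. The result is again a disk graph.

**Lemma 5.** Given the table of a disk graph with s terminals, any sequence of zips that creates no negative cycle can be performed, and the final table written out, in O(s²) time. At any moment, a row can be read in O(s) time.

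*Proof.* To identify a and b, we insert the zero-length arcs a→b and b→a in turn. When the j-th arc a→b is inserted, we store the current vectors α_j(x) = D(x,a) and β_j(y) = D(b,y). The new distances are

min{ D(x,y), α_j(x) + β_j(y) }.

For each terminal x and each interval, we keep a doubly linked list that partitions the interval into *blocks*. A block labelled 0 means that D(x,y) has its initial value there. A block labelled j means that D(x,y) = α_j(x) + β_j(y) there.

A row can be read in O(s) time. So can a column at the end of an interval. Computing α_j and β_j, and retiring terminals, therefore take O(s) time.

Consider one insertion a→b and drop the subscript j. Number the current terminals along the boundary as b = 1, 2, …, m = a. Three instances of (1) are

- (i) α(x) + β(y) ≥ D(x,y) + D(b,a), for x ≤ y;
- (ii) D(x,y′) + β(y) ≥ D(x,y) + β(y′), for y′ ≤ y ≤ x;
- (iii) D(x′,y) + α(x) ≥ D(x,y) + α(x′), for y ≤ x ≤ x′.

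Rows with α(x) = ∞ do not change. For any other row, let τ(x) be the largest τ ∈ {0,…,x} such that

α(x) + β(y) ≤ D(x,y) for all y ≤ τ.

Suppose the entry (x,y) strictly decreases. Since D(b,a) ≥ 0, (i) gives y < x. Since β(y) is finite, (ii) then gives y ≤ τ(x). So updating row x amounts to giving the label j to the prefix 1,…,τ(x). By (iii), τ(x) is nondecreasing over the rows with finite α(x).

Process these rows in increasing order with a single pointer τ, initially 0. In row x:

1. Remove the prefix 1,…,τ by deleting blocks and trimming at most one.
2. While τ < x and α(x) + β(τ+1) ≤ D(x,τ+1), remove that entry and increment τ.
3. Restore the removed prefix as at most two blocks labelled j.

The prefix starts at the end of a list. Each test reads the first surviving block, so it takes constant time.

An insertion thus makes O(s) tests and creates O(s) blocks. Each block is deleted at most once, and there are at most s insertions. The total time is O(s²). ∎

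To glue two disk graphs along a boundary arc, take their disjoint union, with infinite distances between them, and zip the arc from one end. This takes time quadratic in the total number of terminals.

## 4. A hierarchy of disks

Let G be a simple triangulation of the sphere with N ≥ 4 vertices, and let H be its dual. A *patch* is a set of triangles of G, glued along some of their common edges so as to form a disk. Its *perimeter* is its number of unglued sides. A patch with t triangles has at most t+2 vertices.

We cut patches along paths of interior edges that start on the boundary and whose inner vertices are distinct interior vertices.

- A *slit* ends at a further interior vertex and leaves one patch.
- A *crosscut* ends on the boundary, possibly where it started, and leaves two patches.

Cutting a patch of perimeter b along ℓ edges has *cost* (b+ℓ)².

**Lemma 6.** There is a constant κ with the following property. A patch with t ≥ 2 triangles and perimeter b can be cut, in O(t) time and at total cost O(t+b²), into patches with parameters (t_i, b_i) such that:

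- (a) if b² ≤ κt, then every t_i ≤ t/2 and Σ b_i² = O(t);
- (b) if b² > κt, then Σ b_i² ≤ 3b²/4.

*Proof.* **A central triangle.** Grow a breadth-first forest from all boundary vertices. The interior edges outside the forest are dual to a spanning tree of the triangles.

In case (a), give every triangle weight 1. In case (b), weight each triangle by its number of boundary sides. Let Δ be a centroid of the spanning tree.

We will cut the sides of Δ and the three forest paths from its vertices to the boundary. By the duality of fundamental cycles and cuts, these edges separate the components of the spanning tree minus Δ. So every resulting patch other than Δ has at most half the total weight. The three paths may be long, so we cut them in stages.

**Short cycles.** Let d be the least depth of a vertex of Δ, and let ℓ_i be the number of vertices of depth i. Put i_0 = 0. Given i_{j−1}, let g_j be the least g ≥ 1 with

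i_{j−1} + g ≤ d and ℓ_{i_{j−1}+g} ≤ g,

and put i_j = i_{j−1} + g_j. When no such g exists, put q = j and g_q = d − i_{q−1} + 1, and stop.

For 1 ≤ g < g_j, level i_{j−1}+g has more than g vertices. Hence Σ g_j(g_j−1)/2 ≤ t+2. Also Σ g_j = d+1 ≤ t+2. Therefore

Σ_j g_j² = O(t).  (2)

For 1 ≤ j < q, consider the triangles all of whose vertices have depth at least i_j. They include Δ. Their boundary modulo 2 uses only vertices of depth exactly i_j. It therefore contains a simple cycle C_j that encloses Δ and has at most g_j edges.

To find such cycles in O(t) total time, fix a dual path from Δ to the outside, and search each chosen level for a cycle crossing it an odd number of times.

Let C_0 be the boundary of the patch. The cycles C_0, C_1, … are disjoint and nested in this order, since every vertex inside C_j has depth at least i_j. Each of the three forest paths meets each cycle exactly once. *Zone j* is the annulus between C_{j−1} and C_j, and zone q is the inside of C_{q−1}.

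**The cuts.** For j = 1,…,q−1, the current patch is the inside of C_{j−1}. Slit it along the first forest path as far as C_j, then crosscut along C_j. This detaches zone j as a patch. Cut that patch along the uncut portions of the other two paths. These are crosscuts, because forest paths that meet coincide from there to the boundary.

In zone q, slit along the uncut portions of the three paths, then cut the uncut sides of Δ.

Stage j makes O(1) cuts of length O(g_j) in patches of perimeter O(g_{j−1}+g_j), where g_0 = b. By (2), the total cost is O(t+b²).

**Perimeters.** Write b_i = s_i + r_i, where s_i counts the sides on the original boundary. Then Σ s_i = b. Each zone yields O(1) patches, so (2) gives Σ r_i² ≤ γ²t for an absolute constant γ. Thus

(Σ b_i²)^{1/2} ≤ (Σ s_i²)^{1/2} + γ√t.

This proves (a). In case (b), taking κ ≥ 36 ensures that every s_i ≤ b/2, including the one for Δ. The right side is then at most b(1/√2 + γ/√κ), which proves (b) for large κ. ∎

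Omit one triangle of G. Apply Lemma 6 recursively to the remaining patch until only single triangles are left.

For a large constant B, give a patch the potential B·t·log₂t + b². In both cases of Lemma 6, the total potential drops by Ω(t+b²). So the total time and the total cost are **O(N log N)**.

All perimeters are O(√N). The recursion has depth O(log² N), because a branch has O(log N) steps of type (a), with O(log N) steps of type (b) between consecutive ones.

We now realize the patches as closed disks in the sphere. The *root disk* is the complement of a small neighbourhood of the omitted triangle. A crosscut splits a disk by an arc that follows the path. A slit splits it by an arc that runs up one side of the path and back down the other. This cuts off a *finger*, which contains only disjoint fragments of dual edges.

The *ports* of a disk are the points where its boundary crosses H. We obtain a binary tree of disks in which:

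- each non-leaf disk is split by one arc into its two children;
- each leaf is a finger or contains a single dual vertex with three legs;
- the squared numbers of ports sum to O(N log N).

Leaf tables can be written down directly. By Lemma 5, **the port-to-port distance tables of all the disks can be computed in O(N log N) time.**

**Proof of Theorem 2(2).** Triangulate the digraph using arcs of infinite length. Replace each vertex by a cycle of zero-length arcs in both directions. The result is a 3-connected cubic plane graph H of size O(n), so it is dual to a simple triangulation.

Omit the triangle of a copy of the source and compute all tables. Just before each identified pair is retired, store its column of the current table.

The distances δ from the source to the three root ports follow from a constant-size computation. Now go down the hierarchy, undoing the zips in reverse order. For a point a retired by a zip,

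δ(a) = min_x { δ(x) + D(x,a) },

where D(·,a) is its stored column and x ranges over the terminals that survived that zip. To see this, split a shortest path to a at its last visit to such a terminal. Each zip takes time linear in the number of terminals. At the leaves we obtain the distances to all vertices. ∎

## 5. All minimum cuts from one source

**Lemma 7.** For a vertex z of an N-vertex planar graph G, all values λ(z,u) can be computed in O(N log N) time. If G is generic, so can the partial tree of {e(z,u) : u ≠ z}.

The first statement is Theorem 2(1).

*Proof.* Triangulate G with zero-weight edges. Build the hierarchy and its tables, omitting a triangle at z. Then the point z lies outside every disk.

**Exterior tables.** For a disk R, let E(R) be the closure of its complement. Let Ê(R) be the double cover of E(R) branched at z. It is a disk containing two copies of each port of R.

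Call a closed walk in E(R) *odd* if its lift is not closed. Equivalently, its cut separates z from the faces that meet R. Going down the hierarchy, we compute the table of Ê(R) and the least length μ(R) of an odd closed walk in E(R). At the root this takes constant time, and μ = ∞.

Let R have children R′ and J. Then E(R′) is E(R) with J glued along one arc. So Ê(R′) is Ê(R) with two copies of J glued along the two lifts of that arc.

Form the disjoint union, placing each copy of J next to the start of its arc in the cyclic order. These two starting places divide the terminals into two intervals. Apply Lemma 5, treating the ports of the arc in order and zipping both lifts of one port before moving to the next.

Just before port p is treated, it has copies p_E⁰, p_E¹ in Ê(R) and copies p_J⁰, p_J¹ in the copies of J. Copies with equal superscripts are about to be identified. Record the current distance D(p_E⁰, p_J¹). We claim that μ(R′) is the minimum of μ(R) and the recorded values.

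Each finite recorded value is the length of an odd closed walk. Conversely, some shortest odd closed walk is a simple cycle. It cannot lie in J, since J is a disk avoiding z. If it does not lie in E(R), open it at the last treated port p that it crosses. It then lifts to a path from p_E⁰ to p_J¹ that uses only earlier zips. This proves the claim.

The time at R is quadratic in the numbers of ports of R and its children. The total is O(N log N).

**Values.** For u ≠ z, take the leaf R of a triangle incident with u. A shortest cycle separating z from u either lies in E(R), or consists of two legs in R and a path in E(R).

The first case gives μ(R). For the second, fix a point of ∂R in the face u. A path between two ports closes up to a separating walk exactly when the ends of its lift separate the two lifts of this point on ∂Ê(R). So λ(z,u) is the minimum of μ(R) and O(1) sums of known values.

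**The partial tree.** Let G be generic, and let X_u be the side containing u of the minimum z–u cut. Record the operands of every addition made above. This gives an acyclic graph of size O(N log N).

In it, the value λ(z,u) unfolds into a separating closed walk of that length. The positive-weight edges of this walk are therefore exactly the edges of G leaving X_u. One pass in reverse topological order computes, for every edge e of G,

M(e) = max{ λ(z,u) : e leaves X_u },

with M(e) = 0 if there is no such u.

We claim that X_u is the component of u in the subgraph {e : M(e) < λ(z,u)}. Edges leaving X_u are not in this subgraph. Suppose an edge inside X_u leaves some X_v. The sets are subtrees of 𝒯 rooted at z, so X_v ⊊ X_u. Uniqueness then gives λ(z,v) < λ(z,u). Hence all edges inside X_u are in the subgraph, and X_u is connected. This proves the claim.

Sorting by M and sweeping with union–find now gives the inclusion tree of the sets X_u. This is the required partial tree. ∎

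## 6. All minimum cuts within a small set

For Z ⊆ V, let F(Z) = {e(u,v) : u, v ∈ Z, u ≠ v}. Removing the lightest edge of the subtree spanning Z and using induction shows that |F(Z)| = |Z| − 1. So each part of F(Z) contains exactly one vertex of Z.

**Lemma 8.** If G is a generic N-vertex planar graph and k = |Z| ≤ N^{1/8}, the partial tree of F(Z) can be computed in O(N log N) time.

The rest of this section proves the lemma.

### 6.1 Tiles

Triangulate G with zero-weight edges and run the recursion of Section 4. Mark one triangle at each vertex of Z.

Start with two *tiles*: the omitted triangle and the remaining patch. While some patch tile has several triangles and contains a marked one, refine it according to Lemma 6:

- The first zone, the last zone, and the zones containing a marked triangle contribute their O(1) patches as tiles.
- Each maximal run of other zones is left uncut as one annular tile, a *ring*.

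This gives O(k log² N) tiles, each of perimeter O(√N) and each with a connected dual.

A *gate* is an edge of the triangulation that is not glued inside a tile. We also regard it as the midpoint of its dual edge, where the duals of the adjacent tiles end in stubs. There are K = Õ(k√N) gates. Every vertex of Z is an end of a gate.

In each ring, fix a shortest dual path S between a gate on one boundary cycle and a gate on the other. Draw a curve, the *spoke*, immediately to the left of S, joining ends of these two gates. The *parity* of a walk in the ring is its number of spoke crossings modulo 2.

Cut the ring open along S and glue copies of the resulting *sheet* in a row, separated by copies S_i of S. Among the shortest walks with given ends and parity, take one with the fewest edges off S. Its lift cannot meet both S_i and S_{i+2}, since the portion between them could be replaced by a subpath of S. After a translation, it meets no copy other than S_1 and S_2, so it lies in the three sheets between S_0 and S_3.

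Call these three sheets the *chart* of the ring. The chart of a patch tile is its dual. Build MSSP for the outer face of every chart. This takes O(N log N) time in total. We can then query in O(log N) time:

- the distance within a tile between two gates, with prescribed parity if the tile is a ring;
- the distance within a ring, with prescribed parity, from a gate to a vertex of S;
- the length of a shortest closed walk of odd parity within a ring through a given x ∈ S.

For the last query, the same replacement confines the lift to one sheet. The answer is the distance between the copies of x on S_0 and S_1, and S_0 is on the outer face. For each ring, also store the minimum of this value over x ∈ S.

The gates and spokes form a connected graph of size O(K), the *skeleton*. Fix a spanning tree of it.

### 6.2 One pair in Õ(K) time

Fix distinct u, v ∈ Z. Let C be their minimum cycle and X its side containing u. Let Γ be the u–v path in the skeleton's spanning tree. A closed walk separates u from v exactly when it crosses Γ an odd number of times.

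If C crosses no gate, it lies in a ring whose spoke is on Γ, and it meets that ring's path S. The stored minima of these rings cover this case. From now on, assume that C crosses a gate.

List the vertices and gates of Γ in order, and in place of each spoke list the dual vertices of its path S. Call this sequence Π. It has length O(N) and can be indexed implicitly after O(K) work. Its gates and dual vertices are its *points*.

Each element of Π is on C, on the u-side of C, or on the v-side. Consecutive elements are never on opposite sides.

**Probes.** Let A be a set of gates, and let x be a gate in A or a dual vertex in Π. The *probe* (x,A) finds a shortest closed walk through x that separates u from v and crosses only gates of A.

To compute it, take two copies of each side of each gate in A, one for each parity of crossings with Γ. Join them by zero-length edges across the gates and by two copies of each relevant chart's clique. Parity changes across gates on Γ, and with the sheet number in rings whose spoke is on Γ. If x is a dual vertex, attach its two copies using the last two queries above. Then run FR-Dijkstra between the two parity copies of x. This takes Õ(|A|+1) time.

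Let Y be the side containing u of the resulting walk's cut. A skeleton vertex is in Y exactly when the walk crosses its tree path from u an even number of times. Sorting by Euler-tour position decides this for all ends of gates in A in Õ(|A|+1) time.

**Claim.** Suppose A contains all gates on C and the probe finds a walk W. If x is on C, then Y = X. If x is on the u-side, then Y ⊆ X. If x is on the v-side, then Y ⊇ X.

*Proof.* The first case follows from uniqueness. Let x be on the u-side, and consider an excursion Q of W from C into the v-side. Replacing Q by the arc from Lemma 4 gives another admissible walk through x.

By minimality of W, that arc is trivial and |Q| = 0. So Q is closed and its cut has weight zero, which means that the cut is empty. Thus the cut of W has no edge inside V∖X. Since V∖X is connected and contains v, we get Y ⊆ X. The last case is symmetric. ∎

**The search.** A *state* labels some skeleton vertices u or v, and leaves the others *free*. It also has a left and a right position in Π. The elements strictly between them form its *window*. We maintain that all skeleton vertices in the window are free.

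A gate is *open* if it has a free end, and *forced* if its ends have different labels. A state stores only its two positions and its open gates, with the labels of their ends. Initially only u and v are labelled, and the positions are the ends of Π.

Process a state as follows.

1. If some gate is forced, probe from it using the parent state's open gates (all gates, for the initial state), and stop. Such a gate was open in the parent, so it is noticed when the state is created.
2. If there is no open gate, or no point in the window, stop.
3. Probe from the median point x of the window, using the open gates. If there is no walk, stop. Otherwise create two children.
   - The first labels the free vertices in Y with u. Its left position becomes the last of x and the newly labelled vertices in the window.
   - The second labels the free vertices outside Y with v. Its right position becomes the first of x and the newly labelled vertices in the window.

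Return the shortest walk found, including the stored ring minima.

**Correctness.** Call a state *true* if its labels agree with C, its left position is on the u-side, and its right position is on the v-side. The initial state is true.

Consider a true state with no forced gate. All gates on C are open, and the window contains a point of C. Consecutive points of the window are adjacent on a path S, or lie on the face of a free vertex, whose gates are all open. So x can reach C through open gates, and the probe finds a walk.

By the Claim, either this walk has cut C, or one child is true. If that child has a forced gate, the gate lies on C and step 1 finds the cut. Windows shrink, so the search eventually finds it.

**Time.** The number of points in the window halves at each step, so the depth is O(log N). The free sets of two children partition that of their parent. Hence each gate is open in at most two states of any depth, and the total time is Õ(K).

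### 6.3 Recovering the partition

All pairs together take Õ(k²K) = Õ(N^{7/8}) time. Their walks consist of Õ(N^{7/8}) chart paths. Mark these paths by MSSP in O(N log N) time. The marked edges of positive weight form exactly the union U of the k−1 cuts of F(Z).

Now work in the dual of G itself. By Lemma 4, a shortest path between two vertices of a minimum cycle lies on that cycle. So any two of our cycles have connected or empty intersection. When the cycles are added one at a time, the i-th therefore creates at most i new faces. It follows that G − U has O(k²) components.

Contract these components. Every cut of F(Z) survives and remains the unique minimum for its pairs. A cubic-time maximum flow algorithm finds all of them in O(k²·k⁶) = O(N) time. Arrange the cuts by inclusion and expand the components. This proves Lemma 8. ∎

## 7. Proof of Theorem 1

Make the input generic, and let 𝒯 be its Gomory–Hu tree. An *instance* is the vertex set T of a subtree of 𝒯, together with G_T. Let N be the number of vertices of G_T. We start with T = V.

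Each contracted vertex remembers the tree edge it represents. Once all instances are singletons, we therefore know both ends of every tree edge. Instances with N below a large constant are solved directly.

On any other instance with |T| > 1, perform a *trial*:

1. Draw ⌊N^{1/8}⌋ vertices of T independently and uniformly, forming Z.
2. Split T along F(Z), using Lemmas 8 and 3.
3. In each part T′, let z be its unique sampled vertex. Split T′ along those edges e(z,·) that lie inside it, using Lemma 7 in G_{T′} and Lemma 3.

A trial takes O(N log N) time. It *succeeds* if every resulting part is a singleton or has at most |T|/N^{1/10} vertices. Repeat until a trial succeeds, then recurse on its parts.

**Lemma 9.** A trial fails with probability at most 2N·exp(−⌊N^{1/8}⌋/N^{1/10}).

*Proof.* Call a set a *cluster* if it is a component of T after all tree edges up to some weight threshold are deleted. The clusters form a laminar family of fewer than 2|T| sets, independent of Z. We show that every non-singleton part Y lies in a cluster that avoids Z.

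Let Y arise in step 3 from the sampled vertex z. All edges at z are removed in that step, so z ∉ Y. Let e be the edge leaving Y towards z. Since e was removed in step 3, it is lighter than every edge between it and z.

Every edge inside Y is heavier than e. Otherwise some edge inside Y would be the lightest on a path from z, and would have been removed. So Y lies in a cluster Ŷ whose edges are all heavier than e.

If Ŷ contained some z′ ∈ Z, then e = e(z,z′), and e would already have been removed in step 2. Hence Ŷ avoids Z.

A fixed cluster with more than |T|/N^{1/10} vertices avoids Z with probability at most exp(−⌊N^{1/8}⌋/N^{1/10}). A union bound completes the proof. ∎

**Cost of the successful trials.** Put n_j = n^{2^{−j}}. Say that an instance has *class j* if n_{j+1} < N ≤ n_j.

In class j we have |T| ≤ n_j, and each non-singleton child is smaller by a factor of at least n_j^{1/20}. So a chain of nested instances contains at most 20 non-singleton instances of class j. These instances can therefore be divided into 20 families, each consisting of disjoint subtrees of 𝒯.

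For each instance, N is |T| plus the number of tree edges leaving T. So ΣN ≤ 3n within one family. The successful trials take total time

Σ_j O(n log n_j) = Σ_j O(2^{−j} n log n) = O(n log n).

**Repeated trials.** By Lemma 9, with probability 1 − exp(−n^{Ω(1)}) no trial with N ≥ √n fails.

For a smaller instance I, let c_I = O(N log N) bound the cost of a trial, and let r_I be its number of trials. Conditioned on the past, each trial succeeds with probability at least 1/2. Choose θ = Θ(1/(√n log n)) so that θc_I ≤ 1/4 for all these instances. Then, conditioned on the past,

E[exp(θ c_I r_I)] ≤ 1/(1 − 2θc_I) ≤ exp(4θc_I).

We always have Σ c_I = O(n log n). Markov's inequality now gives Σ c_I r_I = O(n log n) with probability 1 − exp(−Ω(√n)).

Abort the algorithm if it exceeds a suitable O(n log n) bound. Including the perturbation, the failure probability is at most n^{−c} for large n. Smaller inputs are solved directly. This proves part 1.

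**The cycle basis.** Treat each connected component separately. Apply part 1 to its dual, with loops removed and parallel edges merged. Throughout, let the parameter n be an upper bound on the size of the whole input, and increase c to allow a union bound over components.

The tree cuts are independent, and both sides of each are connected. They therefore form a nested basis of simple cycles in the primal graph.

This basis is minimum, as in [9]. Any cut is the GF(2) sum of the tree cuts of those tree edges uv whose ends it separates. Each of these has weight λ(u,v), which is at most the weight of the given cut. This is the optimality condition for a matroid basis.

The Gomory–Hu tree gives the weights and the nesting of the cycles. To list a cycle, number the tree's vertices in preorder. Put the ends of all dual edges in an array, sorted by the number of their vertex, and store with each the number of the opposite end.

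The cut of a subtree numbered i,…,j consists of the entries, within one contiguous range, whose stored value is below i or above j. Constant-time range-minimum and range-maximum queries report them in time linear in their number, using O(n) space. Linking the edges at their common endpoints puts them in cyclic order. This proves part 2. ∎
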